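# The word problem in every Artin group is solvable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give every finitely generated Artin group a system of integer coordinates on which the standard generators act by explicit piecewise-linear formulas. As a consequence, the word problem and the membership problem for standard parabolic subgroups are solvable in $O(n^5)$ bit operations. There is no restriction on the Coxeter matrix.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a finite nonempty set $S$. Let $W$ be its Coxeter group, and let

$$A=\langle \sigma_s\ (s\in S)\mid \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\ \ (s\ne t,\ m_{st}<\infty)\rangle$$

be its Artin group. For $U\subseteq S$, let $A_U=\langle\sigma_s:s\in U\rangle$.

### Previous results

Holt and Rees [HR] proved that Artin groups of large type are shortlex automatic, which solves their word problem in quadratic time. Blasco-García, Cumplido, Holt, Morris-Wright and Rees [BCHMR] extended the rewriting method, again in quadratic time, to all diagrams without an $A_3$ or $B_3$ subdiagram. They name the open question behind this work: do all Artin groups have solvable word problem?

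Other methods solve the word problem for spherical type [BS, De], FC type [Al], two-dimensional groups [Ch] and Euclidean type [MS]. Each of these results restricts the diagram.

### New results

**Theorem A.** *For every Artin group $A$ there is a deterministic algorithm which decides, in $O(n^5)$ bit operations, whether a word of length $n$ in the $\sigma_s^{\pm1}$ represents the identity. Within the same bound it decides whether the word represents an element of $A_U$, for any $U\subseteq S$.*

The exponent is the same for all Artin groups. The algorithm computes an analogue of Dynnikov's coordinates for braids [Dy].

**Theorem B.** *There is an injection of $A$ into the set of finitely supported arrays $(a_{k,r})_{k\in\mathbb Z,\,r\ge1}$ of nonnegative integers with the following properties.*

1. *Left multiplication by $\sigma_s^{\pm1}$ is given by explicit formulas involving only $+$, $-$ and $\max$.*
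2. *The array of an element of length $n$ is supported in a range $|k|,r=O(n)$, and its entries have $O(n)$ bits.*

We do not prove automaticity, and the algorithm does not produce geodesics.

### Method and credit

We let $A$ act on complexes of modules over a preprojective algebra, and follow the orbit $X_g$ of one simple module. There are two steps.

*Detection* (§§5–7) shows that $X_g$ determines $g$. Faithfulness theorems of this kind go back to Khovanov–Seidel [KhS] and Brav–Thomas [BT]. Detection alone does not give an efficient algorithm, because the cohomology of $X_g$ can have dimension exponential in the length of $g$.

*Compression* (§4) shows that each cohomology module of $X_g$ is determined by an element of Kashiwara's crystal $B(\infty)$, and computes these elements without constructing the modules. The update rule turns out to be, up to conventions, the braid action on extended crystals of Park [Pk] and Kashiwara–Kim–Oh–Park [KKOP]. The link between reflection functors and crystal reflections is due to Baumann–Kamnitzer [BK].

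In October 2026 OpenAI announced a representation-theoretic proof of the $K(\pi,1)$ conjecture for all Artin groups [OAI]; see the introduction of [HH]. I have not been able to consult that preprint. My detection argument borrows its strategy as I recall it: twist a framing object, weight its layers, and use harmonic extensions over spherical cosets as heights. I also recall a companion preprint on parabolic intersections. A detection theorem, and hence bare decidability, may be contained in or follow from those works, so I claim no priority for either. The contributions claimed here are the polynomial bound and the coordinates. No result of those preprints is assumed, and the detection theorem we need is proved in full.

## 2. Garside preliminaries

For $T\subseteq S$, the subgroup $A_T$ is the Artin group on $T$ [vdL]. Let $A_T^+$ be the monoid generated by the $\sigma_s$ with $s\in T$, and put $A^+=A_S^+$. For $w\in W$, let $\underline w\in A^+$ be the lift of any reduced word for $w$. Such elements are called *simple*.

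Call $T$ *spherical* if $W_T$ is finite, and then let $\Delta_T$ be the lift of its longest element. For spherical $T$ we use the following standard facts [BS, De, Mi].

- Every element of $A_T$ has the form $a^{-1}b$ with $a,b\in A_T^+$.
- The prefix order $\preceq$ makes $A_T^+$ a lattice. Each $A_U^+$ with $U\subseteq T$ is a sublattice, and $\sigma_s\vee\sigma_t=\Delta_{\{s,t\}}$. On simple elements, $\preceq$ is the weak order.
- Each $a\in A_T^+$ has a greatest simple prefix $\operatorname{hd}(a)$, and $\operatorname{hd}(ab)=\operatorname{hd}(a\operatorname{hd}(b))$.

**Lemma 2.1.** *Let $U\subseteq T$ with $T$ spherical. Let $w\in W_T$ be shortest in $W_Uw$, and let $b\in A_T^+$. Suppose $\ell(wt)<\ell(w)$ whenever $\sigma_t\preceq b$. If $w'\in W_T$ and $b'\in A_T^+$ satisfy $\underline{w'}b'\in A_U\underline wb$, then $b'\in A_T^+b$.*

*Proof.* Put $a=\underline wb$. By hypothesis no simple element $\underline w\sigma_t$ is a prefix of $a$, so $\operatorname{hd}(a)=\underline w$. Hence no $\sigma_u$ with $u\in U$ is a prefix of $a$.

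Write $\underline{w'}b'=d^{-1}ea$ with $d,e\in A_U^+$. Then $d\vee e\preceq ea$, so $e^{-1}(d\vee e)\in A_U^+$ is a prefix of $a$ and must be trivial. Thus $x=d^{-1}e$ is positive. Now $\underline{w'}\preceq\operatorname{hd}(xa)=\operatorname{hd}(x\underline w)\preceq x\underline w$. Therefore $b'=(\underline{w'}^{-1}x\underline w)\,b\in A_T^+b$. ∎

## 3. The action

### 3.1 Unfolding

We first pass to a simply-laced diagram, in the manner of Paris [Pa] and Heng–Licata [HL].

For $3\le m<\infty$, let $\Omega_m$ be the path on the vertices $1,\dots,m-1$, with weights $d_m(j)=\sin(j\pi/m)$. Let $\Omega_\infty$ be a 4-cycle with all weights $1$. In each case $d_m$ is a positive eigenvector of the adjacency matrix, with eigenvalue $2\cos(\pi/m)$.

Let $\Omega=\prod_m\Omega_m$, where $m$ runs over the set consisting of $\infty$ and the labels $m_{st}\ge3$. Put $d(\omega)=\prod_m d_m(\omega_m)$. Define a graph $\Gamma$ on the vertex set $\Gamma_0=\{o\}\sqcup(S\times\Omega)$ as follows.

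- The vertex $o$ is adjacent to every other vertex.
- The vertices $(s,\omega)$ and $(t,\omega')$ are adjacent if $m=m_{st}\ge3$, the coordinates $\omega_m,\omega'_m$ are adjacent in $\Omega_m$, and all other coordinates agree.

This graph is connected. It is not Dynkin, since $o$ has valence at least 4. Put $J_s=\{s\}\times\Omega$ and $J_T=T\times\Omega$. No two vertices of $J_s$ are adjacent.

If $s\neq t$ and $m=m_{st}<\infty$, the graph on $J_s\cup J_t$ is a disjoint union of diagrams of type $A_{m-1}$, each 2-coloured by $s$ and $t$. In the braid group of type $A_{m-1}$, the products of the generators of the two colours satisfy the braid relation of length $m$, both sides being the Garside element [BS, §5]. So $\sigma_s\mapsto\prod_{i\in J_s}\sigma_i$ defines a homomorphism from $A$ to the Artin group $A_\Gamma$. It induces a homomorphism $w\mapsto\tilde w$ from $W$ to $W_\Gamma$.

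Let $(\delta_i)$ be the standard basis of $\mathbb R^{\Gamma_0}$. The generators of $W_\Gamma$ act by

$$r_i\nu=\nu-\langle\nu,i\rangle\delta_i,\qquad \langle\nu,i\rangle=2\nu_i-\sum_{j\sim i}\nu_j .$$

Let $V$ be the real vector space with basis $\alpha_t$, for $t\in\hat S=S\sqcup\{o\}$. Order it coordinatewise, and let $V_T$ be the span of the $\alpha_t$ with $t\in T$. For distinct $s,t\in S$ put $c_{st}=2\cos(\pi/m_{st})$, and put $c_{so}=\sum_\omega d(\omega)>0$. For $s\in S$ and $z\in V$ define

$$\partial_sz=2z_s-\sum_{t\in\hat S\setminus\{s\}}c_{st}z_t,\qquad s\cdot z=z-(\partial_sz)\alpha_s .$$

Define $\pi:\mathbb R^{\Gamma_0}\to V$ by $\pi\delta_o=\alpha_o$ and $\pi\delta_{(s,\omega)}=d(\omega)\alpha_s$. The eigenvector property gives $\pi\tilde s=s\pi$. Hence $W$ acts on $V$, and $V_S$ is its usual geometric representation.

Reduced words in $W$ unfold to reduced words in $W_\Gamma$. Indeed, if $\ell(ws)>\ell(w)$, then $w\alpha_s$ is positive. Applying $\pi$ shows that each root $\tilde w\delta_i$ with $i\in J_s$ is positive. So $\ell(\tilde w\tilde s)=\ell(\tilde w)+|J_s|$.

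### 3.2 Twists

Let $\Lambda$ be the completed preprojective algebra of $\Gamma$ over $\mathbb C$, with vertex idempotents $e_i$ and simple modules $\mathsf S_i$. A *module* will mean a finite-dimensional left $\Lambda$-module. Its dimension vector is $\dim M=(\dim_{\mathbb C} e_iM)_i$. A module supported at the single vertex $i$ is a sum of copies of $\mathsf S_i$.

Let $I_i=\Lambda(1-e_i)\Lambda$, so that $I_i^2=I_i$. The largest quotient of $M$ supported at $i$ is $M/I_iM$. Write $\operatorname{soc}_iM$ for the largest submodule supported at $i$.

Let $\mathcal C$ be the full subcategory of the derived category of $\Lambda$ whose objects have finite-dimensional total cohomology. We use two facts about connected non-Dynkin graphs; see [BIRS, §III.1] and [BKT, §5].

**(P1)** Each simple left or right module has a resolution $0\to P_i\to\bigoplus_{j\sim i}P_j\to P_i\to\mathsf S_i\to0$ by the vertex projectives, with maps given by the arrows. In particular $\operatorname{Ext}^p$ between modules vanishes for $p>2$.

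**(P2)** The functor $G_i=I_i\otimes^{\mathbf L}_\Lambda-$ is an autoequivalence of $\mathcal C$. If $v=r_{i_1}\cdots r_{i_l}$ is reduced, then $G_{i_1}\cdots G_{i_l}\cong I_v\otimes^{\mathbf L}_\Lambda-$. Here $I_v$ is a tilting ideal that depends only on $v$ and has projective dimension at most one on each side.

Thus $A_\Gamma$, and hence $A$, acts on the isomorphism classes of objects of $\mathcal C$. Since reduced words unfold to reduced words, (P2) gives:

**(P3)** The functor of a simple element $\underline w$ sends modules to complexes with cohomology in degrees $-1,0$. Its inverse sends modules to complexes with cohomology in degrees $0,1$.

For $j\ne i$ we have $e_jI_i=e_j\Lambda$. By (P1), $e_iG_iM$ is the complex $e_iM\to\bigoplus_{j\sim i}e_jM$ in degrees $-1,0$. This gives:

**(P4)** The functor $G_i$ preserves $\dim e_jH^k$ for $j\ne i$, and acts by $r_i$ on $\sum_k(-1)^k\dim H^k$. For a module $M$, we have $H^{-1}(G_iM)\cong\operatorname{soc}_iM$, and the kernel of $I_i\otimes M\to I_iM$ is supported at $i$.

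For $g\in A$ define

$$X_g=g\cdot\mathsf S_o,\qquad y^k(g)=\pi\big(\dim H^k(X_g)\big)\in V_{\ge0}.$$

**Theorem 3.1 (detection).** *An element $g$ lies in $A_U$ if and only if $y_s^k(g)=0$ for all $k\in\mathbb Z$ and all $s\in S\setminus U$.*

The case $U=\emptyset$ detects the identity. We prove Theorem 3.1 in §§5–7, after deducing Theorems A and B from it.

## 4. The algorithm

### 4.1 Generic modules

The modules of dimension vector $\nu$ form Lusztig's nilpotent variety $\Lambda(\nu)$. It has pure dimension $\sum_{\{i,j\}}\nu_i\nu_j$, where the sum is over the edges of $\Gamma$ [Lu, §12].

Kashiwara and Saito [KaS, §5] identify the set of irreducible components of all the $\Lambda(\nu)$ with the crystal $B(\infty)$ of $\Gamma$. Write $\nu(b)$ for the dimension vector of a component $b$. The crystal structure is as follows.

- The number $\varepsilon_i(b)$ is the generic dimension of $M/I_iM$ on $b$.
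- Let $\Lambda(\nu)_c$ be the locus where this dimension equals $c$. The correspondence $M\mapsto I_iM$ between $\Lambda(\nu)_c$ and $\Lambda(\nu-c\delta_i)_0$ is realized by a variety mapping smoothly, with connected fibres, onto both. The resulting bijection of components is $\tilde e_i^{\max}$, and its inverse is $\tilde f_i^{\,c}$.
- Duality induces Kashiwara's involution $*$. The starred operations are described in the same way, using $\operatorname{soc}_iM$ and $M/\operatorname{soc}_iM$.

Call a module $M$ *generic* if its orbit is open in $\Lambda(\dim M)$. The closure of the orbit is then a component $b(M)$. Smooth maps are open, and $\Lambda(\nu-c\delta_i)_0$ is open in $\Lambda(\nu-c\delta_i)$. So if $M$ is generic, then $I_iM$ and $M/\operatorname{soc}_iM$ are generic, and

$$b(I_iM)=\tilde e_i^{\max}b(M),\qquad b(M/\operatorname{soc}_iM)=(\tilde e_i^*)^{\max}b(M).\tag{4.1}$$

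**Lemma 4.1.** *If $X$ is obtained from $\mathsf S_o$ by a sequence of functors $G_i^{\pm1}$, then every $H^k(X)$ is generic.*

*Proof.* We use a standard argument; compare [IU]. We have $\operatorname{Hom}(X,X[1])\cong\operatorname{Ext}^1(\mathsf S_o,\mathsf S_o)=0$. The spectral sequence

$$E_2^{p,q}=\bigoplus_k\operatorname{Ext}^p(H^kX,H^{k+q}X)\ \Longrightarrow\ \operatorname{Hom}(X,X[p+q])$$

is concentrated in $0\le p\le2$, so $E_2^{1,0}$ survives. Hence $M=H^k(X)$ satisfies $\operatorname{Ext}^1(M,M)=0$.

Put $\nu=\dim M$. By [CB, Lemma 1],

$$\tfrac12\dim\operatorname{Ext}^1(M,M)=\dim\operatorname{End}M-\sum_i\nu_i^2+\sum_{\{i,j\}}\nu_i\nu_j .$$

So the orbit of $M$, which has dimension $\sum\nu_i^2-\dim\operatorname{End}M$, has the same dimension as $\Lambda(\nu)$. It is therefore open in one component. Components are unions of orbits, so it meets no other component. ∎

### 4.2 The update rule

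For $b\in B(\infty)$, put $\bar b=(\tilde e_i^*)^{\max}b$ and

$$\rho_i(b)=(\tilde f_i^*)^{\,\varepsilon_i(\bar b)-\langle\nu(\bar b),i\rangle}\ \tilde e_i^{\max}\,\bar b .$$

Define $\rho_i^*$ by exchanging starred and unstarred operations. The next proof shows that the exponents are nonnegative whenever we use these maps.

**Proposition 4.2.** *Let $X$ be as in Lemma 4.1. Put $b_k=b(H^kX)$ and $b'_k=b(H^kG_iX)$. Then*

$$b'_k=\tilde f_i^{\,\varepsilon_i^*(b_{k+1})}\rho_i(b_k),\qquad b_k=(\tilde f_i^*)^{\,\varepsilon_i(b'_{k-1})}\rho_i^*(b'_k).\tag{4.2}$$

*Proof.* Put $M=H^kX$, $M'=H^kG_iX$, $\bar M=M/\operatorname{soc}_iM$ and $N=I_i\otimes M$. Applying $G_i$ to the truncation triangle of $X$ at degree $k$ gives an exact sequence

$$0\to N\to M'\to\operatorname{soc}_iH^{k+1}X\to0 .$$

Since $I_iN=N$, it follows that

$$N=I_iM',\qquad \varepsilon_i(b'_k)=\varepsilon_i^*(b_{k+1}).\tag{4.3}$$

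In particular $N$ is generic.

We have $I_i\otimes\mathsf S_i=I_i/I_i^2=0$, so $N=I_i\otimes\bar M$. Also $\operatorname{soc}_i\bar M=0$, so (P4) gives $\dim N=r_i\dim\bar M$. The surjection $N\to I_i\bar M$ has kernel supported at $i$, and its target has no submodule $\mathsf S_i$. Hence

$$N/\operatorname{soc}_iN\cong I_i\bar M.\tag{4.4}$$

By (4.1), this says that $(\tilde e_i^*)^{\max}b(N)=\tilde e_i^{\max}b(\bar M)$. We recover $b(N)$ from this common element by a power of $\tilde f_i^*$, and $b(\bar M)$ by a power of $\tilde f_i$. The relation $\dim N=r_i\dim\bar M$ determines the exponents, and gives $b(N)=\rho_i(b_k)$ and $b(\bar M)=\rho_i^*(b'_k)$. Now (4.1) and (4.3) give (4.2). ∎

### 4.3 Computing in the crystal

Let $i_1,i_2,\dots$ run periodically through $\Gamma_0$. For $b\in B(\infty)$ put

$$a_r(b)=\varepsilon^*_{i_r}\big((\tilde e^*_{i_{r-1}})^{\max}\cdots(\tilde e^*_{i_1})^{\max}b\big).$$

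We use Kashiwara's embedding theorem in the form given in [NZ, §2.4]. The map $b\mapsto a(b)$ is injective, and $\nu(b)=\sum_ra_r\delta_{i_r}$. Put

$$\gamma_r=a_r+\sum_{q>r}\langle\delta_{i_q},i_r\rangle\,a_q .$$

Then $\varepsilon_i(b)=\max\{\gamma_r:i_r=i\}$. The operator $\tilde f_i$ adds $1$ to $a_r$ at the first position attaining this maximum. If the maximum is positive, $\tilde e_i$ subtracts $1$ at the last position attaining it.

The exponents in (4.2) can be exponentially large, so we need closed formulas for powers.

**Lemma 4.3.** *Let $r_1<\dots<r_h$ be the first $h$ positions labelled $i$, where $r_h$ lies beyond the support of $a(b)$. For $c\ge0$ and $1\le j\le h$ put*

$$\mu_j=\max_{l\le j}\gamma_{r_l},\qquad\lambda_j=\max_{j\le l\le h}\gamma_{r_l},\qquad C_j=\max(0,\ c-\mu_h+\mu_j),$$

*and put $C_0=\lambda_{h+1}=0$. Then $\tilde f_i^{\,c}$ adds $C_j-C_{j-1}$ to $a_{r_j}$, and $\tilde e_i^{\max}$ subtracts $\lambda_j-\lambda_{j+1}$ from $a_{r_j}$. No other coordinate changes.*

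*Proof.* Initially $\gamma_r=0$ for $r\ge r_h$. Adding $1$ at $r_l$ raises $\gamma_{r_l}$ by $1$, raises $\gamma_{r_j}$ by $2$ for $j<l$, and leaves later values unchanged. So each application of $\tilde f_i$ acts at one of $r_1,\dots,r_h$ and raises the maximum by $1$.

While $\mu_j<\mu_h$, an application acts after $r_j$ and reduces $\mu_h-\mu_j$ by $1$. Once this gap is zero it stays zero, and all further applications act at or before $r_j$. So exactly $C_j$ of the $c$ applications act at or before $r_j$.

Similarly, each application of $\tilde e_i$ lowers the maximum by $1$, and the positions at which successive applications act move weakly to the right. They act before $r_j$ exactly while the maximum exceeds the initial value of $\lambda_j$. So exactly $\lambda_j$ of them act at or after $r_j$. ∎

Suppose all coordinate vectors involved are supported in the first $L$ positions. Using running sums and maxima, we can compute each of $\nu$, $\varepsilon_i$, $\tilde e_i^{\max}$ and $\tilde f_i^{\,c}$ with $O(L)$ additions, subtractions and comparisons.

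We can also compute the involution $*$. By definition, $a(b^*)$ is obtained by applying $\tilde e_{i_1}^{\max},\tilde e_{i_2}^{\max},\dots$ to $b$ and recording the successive values $\varepsilon_{i_r}$. This takes $O(L^2)$ operations. The starred operators are the conjugates of the unstarred ones by $*$. So each formula in (4.2) takes $O(L^2)$ operations.

### 4.4 Proof of Theorems A and B

Given a word of length $n$ for $g$, the algorithm proceeds as follows.

1. Unfold it to a word of length $l=|\Omega|n$ in the $G_i^{\pm1}$.
2. Start with $b_0=b(\mathsf S_o)$ and $b_k=b(0)$ for $k\ne0$. The corresponding array has a single nonzero entry, equal to $1$.
3. Read the word from right to left, applying (4.2) by means of §4.3. The result is the array $a_{k,r}(g)=a_r(b(H^kX_g))$.
4. Declare that $g\in A_U$ if and only if $a_{k,r}(g)=0$ whenever $i_r\in J_{S\setminus U}$.

The answer is correct by Theorem 3.1 and the formula $\nu(b)=\sum a_r\delta_{i_r}$. It remains to bound the size of the data.

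*Degrees.* Each letter extends the range of nonzero cohomology by at most one. So only degrees $|k|\le l$ occur.

*Positions.* By (4.3) and (4.4), each new cohomology module is built from a subquotient of the old one by two extensions with semisimple modules. This holds for both $G_i$ and $G_i^{-1}$. Hence all Loewy lengths are at most $2l+1$. Factoring out $\operatorname{soc}_{i_r}$ for one full period of indices kills the whole socle, so it lowers the Loewy length of a nonzero module. The dual statement holds for tops. So $a(b)$ and $a(b^*)$ are supported in the first $L=(2l+1)|\Gamma_0|$ positions.

*Entries.* A letter $G_i^{\pm1}$ changes dimensions only at $i$. By the proof of Proposition 4.2, the new dimension at $i$ in degree $k$ is at most $\sum_{j\sim i}\dim e_jH^k+\dim e_iH^{k\pm1}$. So the total dimension at most doubles, and is always at most $2^l$.

The intermediate modules $\bar M$, $I_i\bar M$ and $N$ are subquotients of old or new cohomology modules, so they satisfy the same bounds.

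There are $O(n)$ letters and $O(n)$ degrees. Each update takes $O(n^2)$ additions, subtractions and comparisons of $O(n)$-bit integers. This proves Theorem A.

The same discussion proves both listed properties in Theorem B. Finally, suppose $g$ and $h$ have the same array. Applying the update rules for $h^{-1}$ shows that $h^{-1}g$ has the array of $1$. So $g=h$ by Theorem 3.1. ∎

## 5. Four properties of the top cohomology

We now prove Theorem 3.1. Put

$$L_k=\{g\in A: y^j(g)=0\text{ for all }j>k\}.$$

Every $g$ lies in some $L_k$. The next proposition contains all the representation theory that remains. Property (Y4) is a form of the Harder–Narasimhan polytope of [BKT].

**Proposition 5.1.**

**(Y1)** *We have $y^0(1)=\alpha_o$, and $y^k(1)=0$ for $k\neq0$. The vectors $y^k(\sigma_sg)$ and $y^k(g)$ agree outside coordinate $s$.*

**(Y2)** *We have $A^+L_k\subseteq L_k$. If $\sigma_s^{-1}g,\sigma_t^{-1}g\in L_k$ and $m_{st}<\infty$, then $\Delta_{\{s,t\}}^{-1}g\in L_k$.*

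**(Y3)** *If $g\in L_k$ and $a\in A^+$, then $y^k(a\sigma_s^2g)\ge y^k(a\sigma_sg)$.*

**(Y4)** *Let $g\in L_k$ and $T\subseteq S$. There is a finite set $P\subset V_{\ge0}$ containing $y^k(g)$ such that, for each $w\in W_T$, the vector $y^k(\underline wg)$ is the greatest element of $wP$. The differences of elements of $P$ span $V_U$ for some $U\subseteq T$.*

*Proof.* Property (Y1) follows from (P4). If $X$ has no cohomology above degree $k$, then neither has $G_iX$, and $H^k(G_iX)=I_i\otimes H^kX$. This gives $A^+L_k\subseteq L_k$. It also gives (Y3), because the multiplication map $I_i\otimes I_i\to I_i$ is onto, tensor products are right exact, and the $G_i$ with $i\in J_s$ commute.

For the rest of (Y2), put $J=J_{\{s,t\}}$, $\Delta=\Delta_{\{s,t\}}$ and $M=H^k(X_g)$. We have $g\in L_k$. For each $i\in J$, the module $M$ has the form $I_i\otimes M'$, so $I_iM=M$. Hence $M$ has no nonzero map to a module supported on $J$.

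Suppose the top cohomology module $N$ of $X_{\Delta^{-1}g}$ lies in a degree $l>k$. By (P4), $N$ is supported on $J$. Applying $\Delta$ to the nonzero map $X_{\Delta^{-1}g}\to N[-l]$ gives a nonzero map $X_g\to Z=(\Delta N)[-l]$. By (P3) and (P4), the cohomology of $Z$ is supported on $J$ and lies in degrees at least $k$. So $\operatorname{Hom}(X_g,Z)=\operatorname{Hom}(M,H^kZ)=0$, a contradiction.

For (Y4), put $M=H^k(X_g)$ and

$$P=\{\pi\dim(M/M'): M'\subseteq M\text{ a submodule supported on }J_T\}.$$

A composition series of the largest such $M'$ proves the assertion about differences.

Let $G$ be the functor of $\underline w$. Put $N=H^0(GM)=H^k(X_{\underline wg})$ and $K=H^{-1}(GM)$. For any quotient $M''$ of $M$, the module $N$ surjects onto $H^0(GM'')$. By (P3) and (P4),

$$\dim N\ge\dim H^0(GM'')\ge\tilde w\dim M''.$$

To obtain equality, apply $G^{-1}$ to the triangle $K[1]\to GM\to N$. By (P3), the long exact sequence shows that $G^{-1}N$ is a module, and gives an exact sequence

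$$0\to H^1(G^{-1}K)\to M\to G^{-1}N\to0 .$$

The left term is supported on $J_T$ by (P4). So $M''=G^{-1}N$ is one of the quotients defining $P$, and $\dim N=\tilde w\dim M''$. Now apply $\pi$. ∎

For $g\in L_k$ and $n\ge1$, properties (Y3) and (Y4) give $y^k(\sigma_t^ng)\ge y^k(\sigma_tg)\ge t\cdot y^k(g)$. Hence, whenever $n\ne0$ and both $g$ and $\sigma_t^ng$ lie in $L_k$,

$$y_t^k(g)+y_t^k(\sigma_t^ng)\ge\sum_{u\in\hat S\setminus\{t\}}c_{tu}\,y_u^k(g).\tag{5.1}$$

## 6. Spherical cosets

### 6.1 Heights

Let $\mathcal D$ be the poset, under inclusion, of cosets $R=A_Tg$ with $T$ spherical. We call $T$ the *type* of $R$. The order complex of $\mathcal D$ is the Deligne complex. It is connected, because the $\sigma_s$ generate $A$.

For spherical $T$, the matrix $(\partial_s\alpha_t)_{s,t\in T}$ is positive definite with nonpositive off-diagonal entries. Its inverse therefore has nonnegative entries. This gives a maximum principle:

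**(MP)** If $z_t\ge0$ for all $t\notin T$ and $\partial_sz\ge0$ for all $s\in T$, then $z\ge0$.

For $y\in V$, let $h_Ty$ be the unique vector that agrees with $y$ outside $T$ and is annihilated by all $\partial_s$ with $s\in T$. It is fixed by $W_T$, and depends only on the coordinates of $y$ outside $T$.

Let $R=A_Tg\in\mathcal D$. By (Y1), the numbers $y_t^j(R)=y_t^j(g)$ with $t\in\hat S\setminus T$ depend only on $R$, and $y^0_o(R)=1$. Define

$$k(R)=\max\{j: y_t^j(R)\ne0\text{ for some }t\notin T\}\ge0,\qquad z(R)=h_T\,y^{k(R)}(g).$$

Then $z(R)$ is nonzero, and it is nonnegative by (MP). Write $|z|$ for the sum of the coordinates of $z$. The *height* of $R$ is

$$\eta(R)=\big(k(R),\,|z(R)|\big),$$

and heights are ordered lexicographically.

The coordinates $y_t^j$ are nonnegative integer combinations of finitely many positive numbers. So only finitely many vectors $z(R)$ have $|z(R)|$ below a given bound. Thus the set of heights is well ordered.

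**Lemma 6.1.** *Let $R\in\mathcal D$ have type $T$, and put $k=k(R)$. Then $R\cap L_k$ is nonempty. Every finite subset of $R\cap L_k$ lies in $A_T^+g_0$ for some $g_0\in R\cap L_k$.*

*Proof.* Suppose $g\in R\cap L_l$ with $l>k$. Then $y^l(g)\in V_T$, so the set $P$ of (Y4) lies in $V_T\cap V_{\ge0}$. The longest element of $W_T$ sends $P$ to nonpositive vectors. Hence $y^l(\Delta_Tg)=0$, and $\Delta_Tg\in L_{l-1}$. Iterating proves the first statement.

Next we show that if $a,b\in A_T^+$ and $a^{-1}g,b^{-1}g\in L_k$, then $(a\vee b)^{-1}g\in L_k$. We use induction on the length of $a\vee b$, and may assume that $\sigma_s\preceq a$ and $\sigma_t\preceq b$ for some $s,t$. Put $\Delta=\sigma_s\vee\sigma_t$. By (Y2), $\Delta^{-1}g\in L_k$.

Apply the induction hypothesis at $\sigma_s^{-1}g$ to the pair $\sigma_s^{-1}a$, $\sigma_s^{-1}\Delta$. This gives $(a\vee\Delta)^{-1}g\in L_k$. Apply it again at $\sigma_t^{-1}g$ to the pair $\sigma_t^{-1}(a\vee\Delta)$, $\sigma_t^{-1}b$. This gives $(a\vee b)^{-1}g\in L_k$.

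Any two elements of $R\cap L_k$ can be written as $a^{-1}g$ and $b^{-1}g$ with $a,b\in A_T^+$. Both lie in $A_T^+(a\vee b)^{-1}g$. The second statement follows by induction on the size of the subset. ∎

### 6.2 Apartments

Fix $R\in\mathcal D$ of type $T$, and put $k=k(R)$ and $z=z(R)$. Every $R'\subseteq R$ has $k(R')\ge k$. By Lemma 6.1, equality holds exactly when $R'$ meets $L_k$.

Let $\mathcal N(R)$ be the poset of cosets $R'\subsetneq R$ such that $k(R')=k$ and $y_s^k(R')<z_s$ for all $s\in T$ outside the type of $R'$. By considering cosets of type $T\setminus\{s\}$ we see that

$$\mathcal N(R)=\emptyset\iff y^k(g)\ge z\ \text{ for all }g\in R\cap L_k.\tag{6.1}$$

Assume $T\ne\emptyset$. For $p\in V_T^*$ write $p_s=p(\alpha_s)$, and write $pw$ for $p\circ w$. Let $C$ be the cone where all $p_s\ge0$. For $p\in C$, let $T(p)=\{s\in T:p_s=0\}$. Define

$$Y=\big((R\cap L_k)\times C\big)/\!\sim,\qquad (g,p)\sim(g',p)\iff g'\in A_{T(p)}\,g .$$

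This is a complex of simplicial cones. Its nonzero faces correspond, reversing inclusion, to the cosets $R'\subsetneq R$ with $k(R')=k$. By (Y1), the formula

$$f[g,p]=p\big(y^k(g)-z\big)$$

defines a continuous function on $Y$ that is linear on each face. It vanishes on the face $R'$ exactly when $z(R')=z$.

Every $q\in V_T^*$ has the form $pw$, where $p\in C$ is unique and $w\in W_T$ is unique up to left multiplication by $W_{T(p)}$. So each $g\in R\cap L_k$ gives a map

$$\psi_g:V_T^*\to Y,\qquad\psi_g(pw)=[\underline wg,p].$$

Projecting to $W$ shows that $\psi_g$ is an embedding. We call its image an *apartment*. Put $F_g=f\circ\psi_g$. Since $W_T$ fixes $z$, property (Y4) gives

$$F_g(q)=\max_{x\in P}\,q(x-z).\tag{6.2}$$

In particular $F_g$ is convex.

Suppose $t\in T$ and $q(\alpha_t)\ge0$. We can write $q=pw$ with $\ell(wt)>\ell(w)$. Then $\psi_{\sigma_tg}(q)=[\underline w\sigma_tg,p]$ and $\psi_{\sigma_tg}(qt)=[\underline w\sigma_t^2g,p]$. Using (Y3), we obtain

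$$\psi_{\sigma_tg}(q)=\psi_g(qt),\qquad F_{\sigma_tg}(q)\le F_{\sigma_tg}(qt)\qquad\text{when }q(\alpha_t)\ge0.\tag{6.3}$$

Now fix $g_0\in R\cap L_k$. For $b\in A_T^+$, let $\Sigma_b$ be the image of $\psi_{bg_0}$. List these apartments in order of nondecreasing length of $b$. For $b\ne1$ put

$$D_b=\{t:\sigma_t\preceq b\},\qquad Q_b=\{q\in V_T^*: q(\alpha_t)\le0\text{ for all }t\in D_b\}.$$

**Lemma 6.2.** *Let $b\ne1$.*

1. *The point $\psi_{bg_0}(q)$ lies in an earlier apartment if and only if $q\notin\operatorname{int}Q_b$.*
2. *The union of the apartments up to and including $\Sigma_b$ deformation retracts onto the union of the earlier ones, without increasing $f$.*

*Proof.* (1) If $q(\alpha_t)\ge0$ for some $t\in D_b$, then (6.3) places the point in $\Sigma_{\sigma_t^{-1}b}$.

Otherwise write $q=pw$ with $w$ shortest in $W_{T(p)}w$. For each $t\in D_b$ we have $p(w\alpha_t)<0$, so $\ell(wt)<\ell(w)$. By Lemma 2.1, the point can lie in $\Sigma_{b'}$ only if $b'\in A_T^+b$. No such $b'$ precedes $b$.

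(2) Write $F=F_{bg_0}$, and regard each $\partial_t$ as an element of $V_T^*$. Let $q\in\operatorname{int}Q_b$ and $t\in D_b$. Then $qt=q+|q(\alpha_t)|\,\partial_t$, and $F(qt)\le F(q)$ by (6.3). By convexity, the one-sided derivative of $F$ at $q$ in the direction $\partial_t$ is nonpositive.

The inverse of the matrix $(\partial_s\alpha_t)_{s,t\in D_b}$ is nonnegative. So there is a nonnegative combination $v$ of the $\partial_t$, $t\in D_b$, with $v(\alpha_t)=1$ for all $t\in D_b$. Directional derivatives of a convex function are sublinear in the direction. Hence $F$ is nonincreasing in the direction $v$ throughout $\operatorname{int}Q_b$.

Move each $q\in Q_b$ along the segment

$$q+\lambda v,\qquad 0\le\lambda\le\min_{t\in D_b}|q(\alpha_t)|.$$

This is a deformation retraction of $Q_b$ onto its boundary, and it does not increase $F$. By (1), it extends by the identity over the earlier apartments. ∎

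**Proposition 6.3.** *The poset $\mathcal N(R)$ is empty or contractible.*

*Proof.* It is empty if $T=\emptyset$. Otherwise let $Y^-=\{f<0\}$. At a point $[g,p]\in Y^-$, shrink to zero the coordinates $p_s$ for which $y_s^k(g)\ge z_s$. This deformation retracts $Y^-$ onto the union of the open faces belonging to $\mathcal N(R)$. That union is the product of $\mathbb R_{>0}$ with a regular cell complex whose face poset is opposite to $\mathcal N(R)$. Hence $Y^-\simeq\mathcal N(R)$.

A compact subset of $Y^-$ meets only finitely many open faces. By Lemma 6.1, it lies in a finite union of apartments $\Sigma_b$ for a suitable $g_0$. By Lemma 6.2, it can be deformed within $Y^-$ into $\Sigma_1\cap Y^-$, which is convex by (6.2). So $Y^-$ is empty or weakly contractible, and Whitehead's theorem applies to $\mathcal N(R)$. ∎

### 6.3 Cosets of equal height

**Proposition 6.4.** *Suppose $R'\subseteq R$, $k(R')=k(R)$ and $z(R')=z(R)$. Then $\mathcal N(R')=\emptyset$ if and only if $\mathcal N(R)=\emptyset$.*

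*Proof.* The "if" direction follows from (6.1). We prove the converse by induction on $|T|$. Suppose that $\mathcal N(R')=\emptyset$ but $\mathcal N(R)\neq\emptyset$. Then $R'\subsetneq R$, and $f$ takes a negative value.

Call a nonzero face $R''$ of $Y$ *flat* if $z(R'')=z$ and $\mathcal N(R'')=\emptyset$. By (6.1), this means that $f$ vanishes on the face and is nonnegative on every chamber containing it. Thus $R'$ is flat. By the induction hypothesis, if $f$ vanishes on two nested nonzero faces, then one is flat exactly when the other is.

Choose $g_0$ so that the union of the $\Sigma_b$ contains both a flat face and a point where $f<0$. By Lemma 6.2, $f$ takes a negative value on $\Sigma_1$. Let $\Sigma_b$ be the first apartment containing a flat face, and write $\psi=\psi_{bg_0}$ and $F=F_{bg_0}$. Choose $q$ with $\psi(q)$ in the relative interior of that face.

The point $q$ is a local minimum of the convex function $F$, with value $0$. So $F\ge0$, and in particular $b\ne1$. The set $K=F^{-1}(0)$ is a convex cone and a union of closed faces.

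By the choice of $b$ and Lemma 6.2(1), we have $q\in\operatorname{int}Q_b$. Take $t\in D_b$. By (6.3), $qt\in K$, and $\psi(qt)$ lies in an earlier apartment. So the open face containing $\psi(qt)$ is not flat. If $K\setminus\{0\}$ were connected, flatness would propagate from $q$ to $qt$ through nested faces. Hence $K\setminus\{0\}$ is disconnected, which forces the convex cone $K$ to be a line. Since $qt-q$ is a nonzero multiple of $\partial_t$, we get

$$K=\mathbb R\,\partial_t .$$

Let $V_U$ be the span of the differences of elements of the set $P$ in formula (6.2) for $F$. Since $F(\pm\partial_t)=0$, the functional $\partial_t$ annihilates $V_U$. On the annihilator of $V_U$, the function $F$ is linear and nonnegative, hence zero. So this annihilator equals $\mathbb R\partial_t$. It follows that $U=T\setminus\{t\}$, and that $c_{tu}=0$ for all $u\in U$.

Thus $\sigma_t$ commutes with $A_U$. Our flat face is a coset $A_Ug'$ with $g'\in L_k$ and $y_t^k(g')=z_t$.

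Let $g\in R\cap L_k$, and write $g=\sigma_t^nag'$ with $a\in A_U$. For every $j$, the vector $y^j(ag')$ agrees with $y^j(g)$ on $U$ and with $y^j(g')$ elsewhere. So $ag'\in L_k$, and flatness gives $y_u^k(g)\ge z_u$ for all $u\in U$.

If $n=0$, then $y_t^k(g)=z_t$. If $n\neq0$, then (5.1) gives

$$y_t^k(g)+z_t\ge\sum_{u\notin T}c_{tu}z_u=2z_t .$$

Hence $y^k(g)\ge z$ for every $g\in R\cap L_k$. By (6.1), this contradicts $\mathcal N(R)\ne\emptyset$. ∎

## 7. Proof of the detection theorem

Let $R\in\mathcal D$ have type $T$, and put $k=k(R)$ and $z=z(R)$. Define

$$E=\{s\in S:\partial_sz\ge0\}\supseteq T,\qquad E^+=\{s\in S:\partial_sz>0\}\subseteq E\setminus T .$$

We first compare $R$ with the cosets above and below it.

**Larger cosets.** Let $U\supseteq T$ be spherical, and put $R_U=A_UR$. Either $k(R_U)=k$ and $z(R_U)=h_Uz$, or $k(R_U)<k$ and $h_Uz=0$. Applying (MP) to $\pm(z-h_Uz)$ gives the following.

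**(a)** If $U\subseteq E$, then $\eta(R_U)\le\eta(R)$. The inequality is strict if $U$ meets $E^+$.

**(b)** If $U\cap E^+=\emptyset$, then $\eta(R_U)\ge\eta(R)$. Equality holds only if $U\subseteq E$, and then $z(R_U)=z$.

We also need a criterion for sphericity.

**(c)** If $s\in E^+$ and $U\subseteq E$ is spherical, then $U\cup\{s\}$ is spherical.

To prove (c), let $E_s$ be the component containing $s$ of the Coxeter diagram on $E$. Let $(v_t)$ be a positive Perron–Frobenius eigenvector of the matrix $(c_{tu})_{t,u\in E_s}$ with zero diagonal, and let $\rho$ be its eigenvalue. Since $z\ge0$,

$$0<\sum_{t\in E_s}v_t\,\partial_tz\le(2-\rho)\sum_{t\in E_s}v_tz_t .$$

So $\rho<2$, and $E_s$ is spherical. It commutes with $U\setminus E_s$, which proves (c).

**Smaller cosets.** Let $R'\subsetneq R$ have type $T'$. If $k(R')>k$, then $\eta(R')>\eta(R)$. If $k(R')=k$, put

$$\operatorname{neg}(R')=\{s\in T\setminus T': y_s^k(R')<z_s\}.$$

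The vector $z(R')-z$ vanishes outside $T$ and is annihilated by $\partial_s$ for $s\in T'$. So (MP) gives:

**(d)** If $\operatorname{neg}(R')=\emptyset$, then $z(R')\ge z$. If $R'\in\mathcal N(R)$, then $\eta(R')<\eta(R)$.

When $\operatorname{neg}(R')\neq\emptyset$, the coset $A_{T\setminus\operatorname{neg}(R')}R'$ belongs to $\mathcal N(R)$.

Call $R$ a *sink* if $E^+=\emptyset$ and $\mathcal N(R)=\emptyset$.

**Lemma 7.1.** *If $R$ is a sink and $R'$ is comparable with $R$, then $\eta(R')\ge\eta(R)$. If equality holds, then $R'$ is a sink.*

*Proof.* By (b) and (d) the inequality holds, and equality forces $k(R')=k$ and $z(R')=z$. In that case $R'$ has the same set $E^+$ as $R$, and $\mathcal N(R')=\emptyset$ by Proposition 6.4. ∎

**Lemma 7.2.** *If $R$ is not a sink, then at least one of the following posets is contractible:*

$$\mathcal L^{\downarrow}=\{R'\subsetneq R:\eta(R')<\eta(R)\},\qquad\mathcal L^{\uparrow}=\{R'\supsetneq R:\eta(R')\le\eta(R)\}.$$

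*Proof.* Recall that pointwise comparable order-preserving maps of posets are homotopic.

Suppose $\mathcal N(R)\ne\emptyset$. By (d), the map $R'\mapsto A_{T\setminus\operatorname{neg}(R')}R'$ is an order-preserving retraction of $\mathcal L^\downarrow$ onto $\mathcal N(R)$. It sends each coset to one containing it. So $\mathcal L^\downarrow$ is contractible by Proposition 6.3.

Suppose instead that there is some $s\in E^+$. Identify the elements $R_U$ of $\mathcal L^\uparrow$ with their types $U$. By (a), $\mathcal L^\uparrow$ contains

$$\mathcal U=\{U\text{ spherical}: T\subsetneq U\subseteq E\}.$$

By (b), every $U\in\mathcal L^\uparrow$ satisfies $U\cap E\ne T$. So $U\mapsto U\cap E$ is a homotopy equivalence from $\mathcal L^\uparrow$ onto $\mathcal U$. By (c), $\mathcal U$ is contracted by the inclusions $U\subseteq U\cup\{s\}\supseteq T\cup\{s\}$. ∎

**Proposition 7.3.** *The coset $\{1\}$ is the only sink, and $\mathcal D$ is contractible.*

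*Proof.* Well-order the cosets that are not sinks, first by increasing height, then by decreasing size of type, and then arbitrarily. Start with the full subcomplex of the order complex of $\mathcal D$ spanned by the sinks. Add the remaining vertices in this order.

Consider the moment when $R$ is added. By Lemma 7.1, every sink comparable with $R$ has strictly smaller height than $R$. So the link of $R$ in the complex already built is exactly the join $\mathcal L^\downarrow*\mathcal L^\uparrow$. This is contractible by Lemma 7.2, so adding $R$ is a homotopy equivalence. By transfinite induction, with compactness at limit stages, the subcomplex of sinks is homotopy equivalent to $\mathcal D$. In particular it is connected.

For $R=\{1\}$ we have $z=\alpha_o$, and $\partial_sz=-c_{so}<0$ for all $s\in S$. So $\{1\}$ is a sink with $E=\emptyset$. By (b), every other coset comparable with it has strictly greater height. By Lemma 7.1, none of these cosets is a sink. Thus $\{1\}$ is an isolated vertex of the connected complex of sinks, and so it is the whole complex. ∎

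*Proof of Theorem 3.1.* If $g\in A_U$, the stated coordinates vanish by (Y1).

Conversely, suppose they vanish. Among the cosets in $\mathcal D$ contained in $A_Ug$, choose $R$ of least height. Its type $T$ is contained in $U$. By (d), $\mathcal N(R)=\emptyset$.

For $s\in S\setminus U$, property (Y1) gives $z(R)_s=0$, so $\partial_sz(R)\le0$. Hence $E^+\subseteq U$. If $s\in E^+$, then (a) and (c) show that $A_{T\cup\{s\}}R$ is a spherical coset of smaller height inside $A_Ug$, which is impossible. So $R$ is a sink. By Proposition 7.3, $R=\{1\}$, and therefore $g\in A_U$. ∎

This completes the proofs of Theorems A and B.

**Remarks.** The case $U=\emptyset$ shows that the unfolding homomorphism $A\to A_\Gamma$ is injective, so every Artin group embeds in a simply-laced one. By [CD], the contractibility of $\mathcal D$ is equivalent to the $K(\pi,1)$ conjecture, so Proposition 7.3 also recovers the theorem announced in [OAI].

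## References

[Al] J. Altobelli, *The word problem for Artin groups of FC type*, J. Pure Appl. Algebra 129 (1998).

[BCHMR] R. Blasco-García, M. Cumplido, D. Holt, R. Morris-Wright, S. Rees, *Rewriting in Artin groups without $A_3$ or $B_3$ subdiagrams*, arXiv:2412.12195.

[BIRS] A. Buan, O. Iyama, I. Reiten, J. Scott, *Cluster structures for 2-Calabi–Yau categories and unipotent groups*, Compos. Math. 145 (2009).

[BK] P. Baumann, J. Kamnitzer, *Preprojective algebras and MV polytopes*, Represent. Theory 16 (2012).

[BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).

[BS] E. Brieskorn, K. Saito, *Artin-Gruppen und Coxeter-Gruppen*, Invent. Math. 17 (1972).

[BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).

[CB] W. Crawley-Boevey, *On the exceptional fibres of Kleinian singularities*, Amer. J. Math. 122 (2000).

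[CD] R. Charney, M. Davis, *The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups*, J. Amer. Math. Soc. 8 (1995).

[Ch] A. Chermak, *Locally non-spherical Artin groups*, J. Algebra 200 (1998).

[De] P. Deligne, *Les immeubles des groupes de tresses généralisés*, Invent. Math. 17 (1972).

[Dy] I. Dynnikov, *On a Yang–Baxter map and the Dehornoy ordering*, Russian Math. Surveys 57 (2002).

[HH] N. Hoda, J. Huang, *From trees to tripods: proof of $K(\pi,1)$ for Artin groups with $ABI$-type spherical parabolics*, arXiv:2602.17983.

[HL] E. Heng, A. Licata, *Stability conditions on Calabi–Yau categories associated to Coxeter groups*, preprint, 2024.

[HR] D. Holt, S. Rees, *Artin groups of large type are shortlex automatic with regular geodesics*, Proc. London Math. Soc. 104 (2012); arXiv:1003.6007.

[IU] A. Ishii, H. Uehara, *Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces*, J. Differential Geom. 71 (2005).

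[KaS] M. Kashiwara, Y. Saito, *Geometric construction of crystal bases*, Duke Math. J. 89 (1997).

[KhS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).

[KKOP] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Braid symmetries on bosonic extensions*, arXiv:2408.07312.

[Lu] G. Lusztig, *Quivers, perverse sheaves, and quantized enveloping algebras*, J. Amer. Math. Soc. 4 (1991).

[Mi] J. Michel, *A note on words in braid monoids*, J. Algebra 215 (1999).

[MS] J. McCammond, R. Sulway, *Artin groups of Euclidean type*, Invent. Math. 210 (2017).

[NZ] T. Nakashima, A. Zelevinsky, *Polyhedral realizations of crystal bases for quantized Kac–Moody algebras*, Adv. Math. 131 (1997); arXiv:q-alg/9703045.

[OAI] OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint released 6 October 2026 (title quoted from memory).

[Pa] L. Paris, *Artin monoids inject in their groups*, Comment. Math. Helv. 77 (2002).

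[Pk] E. Park, *Braid group action on extended crystals*, arXiv:2207.11644.

[vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
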